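\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sub}{sub}
\DeclareMathOperator{\re}{Re}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Raj}{\mathcal{R}}
\newcommand{\Lsp}{\mathcal{L}}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1: #2.}\ }

\title{The converse of the Duistermaat--Guillemin theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a smooth closed Riemannian manifold of dimension $d\geq2$. By a theorem of Duistermaat--Guillemin, the Weyl remainder is $o(\lambda^{d-1})$ if the closed geodesics have Liouville measure zero. The converse was known under cleanness hypotheses. We show that it fails on every closed manifold. On the sphere, the closed geodesics can have nearly full measure while the remainder improves on $O(\lambda^{d-1})$ by any prescribed factor $\lambda^{o(1)}$. This is sharp: on any closed manifold, an improvement by a power of $\lambda$ forces the closed geodesics to have measure zero. We also show that their measure is a spectral invariant, with no hypothesis on the geodesic flow.
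\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
Let $(M,g)$ be a closed connected $C^\infty$ Riemannian manifold of dimension $d\geq2$, with non-negative Laplacian $\Delta$. Let $N(\lambda)$ count the eigenvalues of $\sqrt\Delta$ in $[0,\lambda]$, with multiplicity. Write $\mu$ for the Liouville measure on $S^*M$, normalized by $dx\,d\xi=r^{d-1}dr\,d\mu$, where $r=|\xi|_g$. Then
\[
N(\lambda)=\frac{\mu(S^*M)}{d\,(2\pi)^{d}}\,\lambda^d+R(\lambda),
\]
with $R(\lambda)=O(\lambda^{d-1})$ \cite{Ho68}. Let $\Phi^t$ be the Hamilton flow of $|\xi|_g$, let $\Pi\subset S^*M$ be its set of periodic points, and let $T\colon\Pi\to(0,\infty)$ be the least period. Duistermaat--Guillemin \cite{DG} proved that
\begin{equation}\label{eq:DG}
\mu(\Pi)=0\quad\Longrightarrow\quad R(\lambda)=o(\lambda^{d-1}).
\end{equation}
Zelditch \cite{Ze} proved the reverse implication when the fixed point sets of the flow are clean or almost clean; see also \cite[\S1]{SZ}. We decide it for general smooth metrics.

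Call $\omega\colon[1,\infty)\to[1,\infty)$ \emph{subpolynomial} if $\omega(\lambda)\leq C_\delta\lambda^\delta$ for every $\delta>0$.

\begin{theorem}\label{thm:example}
Let $d\geq2$ and $\varepsilon>0$.
\begin{enumerate}
\item[(a)] Every closed connected $d$-manifold $M$ has a smooth metric such that $R(\lambda)=o(\lambda^{d-1})$ and
\begin{equation}\label{eq:most}
\mu(\Pi)>(1-\varepsilon)\,\mu(S^*M).
\end{equation}
\item[(b)] Let $\omega$ be subpolynomial. There are smooth metrics on $\Sph^d$, arbitrarily $C^\infty$-close to the round one, which satisfy \eqref{eq:most} and
\[
R(\lambda)=O\big(\lambda^{d-1}/\omega(\lambda)\big).
\]
\end{enumerate}
\end{theorem}

The restriction on $\omega$ cannot be relaxed to a power. With a power saving the converse of \eqref{eq:DG} holds for all metrics, even if the saving is only assumed on average.

\begin{theorem}\label{thm:converse}
Let $\delta>0$.
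\begin{enumerate}
\item[(a)] If $\Lambda^{-1}\int_0^\Lambda|R(\lambda)|\,d\lambda=O(\Lambda^{d-1-\delta})$, then $\mu(\Pi)=0$.
\item[(b)] If the counting functions of two smooth closed Riemannian $d$-manifolds satisfy
\[
\Lambda^{-1}\int_0^\Lambda|N_1(\lambda)-N_2(\lambda)|\,d\lambda=O(\Lambda^{d-1-\delta}),
\]
then $\mu_1(\Pi_1)=\mu_2(\Pi_2)$.
\end{enumerate}
In particular, the spectrum of $\Delta$ determines $\mu(\Pi)$.
\end{theorem}

Thus one can hear whether the hypothesis of \eqref{eq:DG} holds. Part (b) is also sharp: compare a sphere from Theorem \ref{thm:example}(b) with a flat torus of the same volume, which has $\mu(\Pi)=0$ and a power saving.

To pass from the sphere to other manifolds we use the following criterion.

\begin{proposition}\label{prop:criterion}
The estimate $R(\lambda)=o(\lambda^{d-1})$ holds if and only if $\int_\Pi e^{i\lambda T}\,d\mu\to0$ as $\lambda\to+\infty$.
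\end{proposition}

\subsection{Strategy of proof}
A closed geodesic of length $T$ enters the wave trace with the phase $e^{i\lambda T}$. Lengths of closed geodesics are critical values of smooth functions, so they are constant in smooth families and form a set of Hausdorff dimension zero. They can still vary over a Cantor set of geodesics of positive measure, and then the phases can cancel. In \S\ref{sec:sphere} we arrange this on a sphere of revolution, whose action function has plateaus of random heights at all scales.

For Theorem \ref{thm:converse}, we show in \S\ref{sec:trace} that the leading part of the wave trace is given by a complex measure, and we compute the singular part of that measure. A power saving implies that the measure vanishes on sets of dimension zero, so its singular part is zero. Contributions of different geodesics may cancel, since they carry Maslov factors $\kappa\in\{\pm1,\pm i\}$. We get around this by summing over all iterates. The regularized sum $\kappa+\kappa^2+\cdots$ has real part $-1/2$ for each of the four values, and so the regularized mass of the singular part has real part $-\mu(\Pi)/2$.

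\subsection{Prior results}
Periodicity of the whole flow is characterized by clustering of the eigenvalues \cite[\S3]{DG}. The converse of \eqref{eq:DG} in \cite{Ze} allows intermediate cases, such as manifolds containing an equatorial band of the round sphere. Sogge--Zelditch \cite[Theorem 1.5]{SZ} proved a pointwise version, again assuming almost cleanness. Quantitative forms of the direct implication are due to Canzani--Galkowski \cite{CG}, among others.

The closest work without a cleanness hypothesis is that of Safarov \cite{Sa}, developed in \cite{SV}. It describes $N(\lambda)$ up to $o(\lambda^{d-1})$, and up to small shifts of $\lambda$, by an oscillating second term given by an integral over $\Pi$. The ``if'' part of Proposition \ref{prop:criterion} can be read off from that formula, and the singular measure in Proposition \ref{prop:trace} is its counterpart in the time variable. Our use of density points also comes from this theory. By Theorem \ref{thm:example}, however, asymptotics with error $o(\lambda^{d-1})$ do not determine $\mu(\Pi)$. Integral representations of the trace near degenerate orbits appear in Popov \cite{Po}.

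When the subprincipal symbol is nonzero, its averages provide a phase that varies smoothly across the periodic orbits. Doll--Gannot--Wunsch \cite{DGW} use the resulting cancellation to improve the Weyl law for perturbed harmonic oscillators, whose flow is periodic. As in \cite[\S5]{DGW}, we integrate first in the time and radial variables and then study the remaining oscillatory integral. For the Laplacian the subprincipal symbol vanishes, and the phase has to come from the lengths themselves.

\section{Fourier transforms of measures}

For a finite complex Borel measure $\sigma$ on $\RR$, put
\[
\check\sigma(\lambda)=\int e^{it\lambda}\,d\sigma(t),
\]
and use the same notation for integrable functions. The spectrum will give information only as $\lambda\to+\infty$, so we need one-sided statements. Let $\Raj$ be the space of those $\sigma$ with $\check\sigma(\lambda)\to0$ as $\lambda\to+\infty$. It is closed in the total variation norm, is preserved by positive dilations, and contains the absolutely continuous measures. The first lemma is classical; see \cite{Ly}.

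\begin{lemma}\label{lem:rajchman}
If $\sigma\in\Raj$ and $\sigma'$ is a finite measure with $\sigma'\ll|\sigma|$, then $\sigma'\in\Raj$.
\end{lemma}

\begin{proof}
Write $\sigma'=f\sigma$ with $f\in L^1(|\sigma|)$. The claim is clear for $f(t)=e^{iat}$, $a\in\RR$, and these functions span a dense subspace of $L^1(|\sigma|)$.
\end{proof}

The second lemma is of F.\ and M.\ Riesz type, and is proved by the usual method of analytic peak functions. See \cite{HJ} for related results.

\begin{lemma}\label{lem:riesz}
Suppose that $\int_1^\infty|\check\sigma(\lambda)|^2\lambda^{-2s}\,d\lambda<\infty$ for some $s\in(0,1/2)$. Then $|\sigma|(E)=0$ for every Borel set $E$ of Hausdorff dimension zero.
\end{lemma}

\begin{proof}
For $f\in L^2(\RR)$ let
\[
\|f\|_s^2=\iint\frac{|f(t)-f(t')|^2}{|t-t'|^{1+2s}}\,dt\,dt'=c_s\int|\lambda|^{2s}|\hat f(\lambda)|^2\,d\lambda.
\]
Since $\check\sigma$ is bounded and $s<1/2$, the integral in the hypothesis also converges over $(0,\infty)$. Let $f$ belong to the Hardy space $H^2$ of the upper half-plane, and be bounded and continuous up to the boundary. Then $\hat f$ is supported in $[0,\infty)$, and Cauchy--Schwarz gives
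\begin{equation}\label{eq:pairing}
\Big|\int f\,d\sigma\Big|=\lim_{y\downarrow0}\frac1{2\pi}\Big|\int_0^\infty e^{-y\lambda}\hat f(\lambda)\check\sigma(\lambda)\,d\lambda\Big|\leq C\|f\|_s.
\end{equation}

By regularity it is enough to prove $\sigma(K)=0$ for each nonempty compact $K\subset E$. Given $n\geq1$, cover $K$ by finitely many intervals $[t_j-r_j,t_j+r_j]$ with $t_j\in K$ and $\sum r_j^{1/2-s}\leq n^{-2}$. Set
\[
h_n(t)=n\sum_j\frac{r_j}{r_j-i(t-t_j)},\qquad f_n=1-e^{-h_n}.
\]
Then $h_n\in H^2$, and $\re h_n\geq0$ in the closed upper half-plane. On $K$ we have $\re h_n\geq n/2$, while $|h_n(t)|\leq1/(n\dist(t,K))$ for real $t\notin K$. By scaling, $\|h_n\|_s\leq Cn\sum r_j^{1/2-s}\leq C/n$.

The map $h\mapsto1-e^{-h}$ is $1$-Lipschitz on $\{\re h\geq0\}$ and vanishes at $0$. Hence $f_n\in H^2$ and $\|f_n\|_s\leq C/n$. Moreover $|f_n|\leq2$, and $f_n$ converges pointwise on $\RR$ to the indicator function of $K$. Now \eqref{eq:pairing} gives $\sigma(K)=0$.
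\end{proof}

\section{Singularities of the wave trace}\label{sec:trace}

\subsection{The leading term}
Let $U(t)=e^{-it\sqrt\Delta}$, acting on half-densities. For $\chi\in C_c^\infty((0,\infty))$ define
\begin{equation}\label{eq:I}
I_\chi(\lambda)=\int e^{it\lambda}\chi(t)\Tr U(t)\,dt=(\check\chi'*N)(\lambda),
\end{equation}
where $N$ and $R$ are extended by zero to $\lambda<0$. All moments of $\check\chi$ vanish, so as $\lambda\to+\infty$
\begin{equation}\label{eq:IR}
I_\chi(\lambda)=(\check\chi'*R)(\lambda)+O(\lambda^{-\infty}).
\end{equation}
Let $\Lsp=\{kT(z):z\in\Pi,\ k\geq1\}$ be the length spectrum. It is closed, and $T$ is a Borel function with a positive lower bound.

\begin{proposition}\label{prop:trace}
The set $\Lsp$ has Hausdorff dimension zero. There is a locally finite complex measure $m$ on $(0,\infty)$ such that, for each $\chi\in C_c^\infty((0,\infty))$,
\begin{equation}\label{eq:trace}
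I_\chi(\lambda)=\Big(\frac\lambda{2\pi}\Big)^{d-1}\int e^{it\lambda}\chi(t)\,dm(t)+O(\lambda^{d-2}),\qquad\lambda\to+\infty.
\end{equation}
The singular part of $m$ with respect to Lebesgue measure is
\begin{equation}\label{eq:singular}
m^{\mathrm s}=\sum_{k\geq1}(kT)_*\big(\kappa^k\,\mu|_\Pi\big)
\end{equation}
for a measurable function $\kappa\colon\Pi\to\{\pm1,\pm i\}$.
\end{proposition}

\begin{proof}
The argument has four steps.

\step{1}{Localization}
Fix $t_0>0$ and $z_0\in S^*M$. Let $\beta(t)$ be a cutoff supported near $t_0$. Let $A$ be a classical pseudodifferential operator of order zero, microsupported near $z_0$, with principal symbol $\alpha$. We use the following standard facts \cite{DG}, \cite[\S\S25.3, 29.1]{Ho4}, which hold when these supports are small enough.

If $\Phi^{t_0}z_0\neq z_0$, then $\beta(t)\Tr U(t)A$ is smooth. If $\Phi^{t_0}z_0=z_0$, there are coordinates near the base point of $z_0$ in which, for $t$ near $t_0$ and up to a smooth function, $U(t)A$ has the kernel
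\begin{equation}\label{eq:kernel}
(2\pi)^{-d}\int e^{i(\varphi(t,x,\eta)-y\cdot\eta)}a(t,x,\eta)\,d\eta.
\end{equation}
(Only the $y$ coordinates have to be specially chosen, so we may use the same ones for $x$.) The phase is homogeneous of degree one in $\eta$, and
\begin{equation}\label{eq:generating}
\Phi^t(\partial_\eta\varphi,\eta)=(x,\partial_x\varphi),\qquad\partial_t\varphi=-|\partial_x\varphi|_g.
\end{equation}
The amplitude is a classical symbol of order zero, supported in a small conic neighborhood of $z_0$. Because $\sqrt\Delta$ has zero subprincipal symbol, the leading term of $a$ is
\begin{equation}\label{eq:maslov}
a_0=\kappa_0\,|\det\partial_x\partial_\eta\varphi|^{1/2}\,\alpha(\partial_\eta\varphi,\eta),
\end{equation}
with a constant Maslov factor $\kappa_0\in\{\pm1,\pm i\}$.

By compactness of $S^*M$ we can choose countably many pairs $(\beta,A)$ of these two kinds, locally finite in $t$, with $\sum\beta(t)A=\mathrm{Id}$ for all $t>0$. A pair of the first kind contributes $O(\lambda^{-\infty})$ to $I_\chi$.

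\step{2}{Stationary phase}
Consider a pair of the second kind. For $z=(x,\xi)\in S^*M$ let $\psi(t,z)=\varphi(t,x,\xi)-x\cdot\xi$. By \eqref{eq:generating} and Euler's identity, $\psi=0$ and $\partial_t\psi=-1$ wherever $\Phi^tz=z$. In particular, near $(t_0,z_0)$ the zero set of $\psi$ is the graph of a smooth function $t=\tau(z)$. We take the supports in Step 1 so small that they lie in this neighborhood.

Set $y=x$ in \eqref{eq:kernel} and $\eta=\lambda r\xi$. The contribution of our pair to $I_\chi(\lambda)$ becomes
\[
\Big(\frac\lambda{2\pi}\Big)^{d}\int e^{i\lambda(t+r\psi(t,z))}\chi(t)\beta(t)\,a(t,x,\lambda r\xi)\,r^{d-1}\,dt\,dr\,d\mu(z).
\]
For $r$ outside a compact subset of $(0,\infty)$ we have $|1+r\partial_t\psi|\geq c(1+r)$, and integration by parts in $t$ shows that this region is negligible. For fixed $z$, the only critical point in $(t,r)$ is $t=\tau(z)$, $r=|\partial_t\psi|^{-1}$. The Hessian there has determinant $-(\partial_t\psi)^2$ and signature zero. Stationary phase, uniformly in $z$, gives
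\[
\Big(\frac\lambda{2\pi}\Big)^{d-1}\int e^{i\lambda\tau(z)}\chi(\tau(z))\,b(z)\,d\mu(z)+O(\lambda^{d-2}),
\]
where $b$ is the value of $\beta a_0|\partial_t\psi|^{-d}$ at $t=\tau(z)$. This proves \eqref{eq:trace}, with $m$ the sum of the measures $\tau_*(b\mu)$.

\step{3}{The critical set}
Let $C=\{d\tau=0\}$. By homogeneity, $z\in C$ exactly when $d_{x,\eta}(\varphi-x\cdot\eta)=0$ at $(\tau(z),z)$. By \eqref{eq:generating}, this means that $\Phi^{\tau(z)}z=z$. Conversely, every solution of $\Phi^tz=z$ in our neighborhood has $t=\tau(z)$. Thus $\Lsp$ is the union of the countably many sets $\tau(C)$. The critical values of a $C^k$ function of $n$ variables have zero $(n/k)$-dimensional Hausdorff measure \cite[Theorem 3.4.3]{Fe}. It follows that $\Lsp$ has dimension zero.

Off $C$ the function $\tau$ is a submersion, and it pushes $b\mu$ forward to an absolutely continuous measure. The singular part of $\tau_*(b\mu)$ is therefore $\tau_*(b\mu|_C)$.

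Let $z$ be a Lebesgue density point of $C$, and put $t=\tau(z)$. The map $z'\mapsto\Phi^{\tau(z')}z'$ is the identity on $C$, so its differential at $z$ is the identity. Since $d\tau(z)=0$ and the flow is homogeneous, $d\Phi^t$ is the identity on $T_z(T^*M)$. Differentiating \eqref{eq:generating}, we find that
\begin{equation}\label{eq:cubic}
\varphi(t,x,\eta)-x\cdot\eta=O(|(x,\eta)-z|^3).
\end{equation}
In particular,
\begin{equation}\label{eq:b}
b(z)=\kappa_0\,\beta(t)\alpha(z).
\end{equation}

\step{4}{Iteration of the Maslov factor}
Keep this point $z=(x_1,\xi_1)$, and suppose that $\beta(t)\alpha(z)\neq0$. By a wave packet at $z$ we mean a family
\[
u_\lambda=\lambda^{d/4}e^{i\lambda(x-x_1)\cdot\xi_1}f\big(\lambda^{1/2}(x-x_1)\big)|dx|^{1/2}+o_{L^2}(1),
\]
with $0\neq f\in C_c^\infty(\RR^d)$. This notion is independent of the coordinates: a change of coordinates only composes $f$ with a linear map and multiplies it by a constant and a quadratic phase. We have $Au_\lambda=\alpha(z)u_\lambda+o_{L^2}(1)$.

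Apply \eqref{eq:kernel} to the main term of $u_\lambda$, and substitute $x=x_1+\lambda^{-1/2}X$ and $\eta=\lambda\xi_1+\lambda^{1/2}\Xi$. By \eqref{eq:cubic}, $\varphi-x\cdot\eta\to0$ for fixed $(X,\Xi)$. Since $\hat f(\Xi)$ decays rapidly, dominated convergence gives
\[
\langle U(t)Au_\lambda,u_\lambda\rangle\to\kappa_0\,\alpha(z)\|f\|_{L^2}^2.
\]
As $U(t)$ is unitary and $|\kappa_0|=1$, we conclude that
\begin{equation}\label{eq:packet}
U(t)u_\lambda=\kappa_0u_\lambda+o_{L^2}(1)
\end{equation}
for every wave packet at $z$. So $\kappa_0$ depends only on $(t,z)$.

Almost every $z\in\Pi$ is a density point of each of the sets $C$ that contain it. For such $z$, let $\kappa(z)$ be the factor in \eqref{eq:packet} at $t=T(z)$. Iterating \eqref{eq:packet} shows that the factor at $t=kT(z)$ is $\kappa(z)^k$. Summing \eqref{eq:b} over all pairs, with $\sum\beta(t)\alpha(z)=1$, gives \eqref{eq:singular}.
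\end{proof}

\subsection{Recovering the Liouville measure}

\begin{lemma}\label{lem:mass}
Let $\Pi'\subset\Pi$ be a Borel set, and let $m'=\sum_{k\geq1}(kT)_*(\kappa^k\mu|_{\Pi'})$. There is a constant $c$ such that
\[
\re\int e^{-st}\,dm'(t)=\frac cs-\frac12\,\mu(\Pi')+o(1),\qquad s\downarrow0.
\]
In particular $m'$ determines $\mu(\Pi')$, and $m'=0$ implies $\mu(\Pi')=0$.
\end{lemma}

\begin{proof}
Summing a geometric series, the left side is $\int_{\Pi'}F_\kappa(sT)\,d\mu$, where
\[
F_1(y)=\frac1{e^y-1},\qquad F_{-1}(y)=-\frac1{e^y+1},\qquad F_{\pm i}(y)=-\frac1{e^{2y}+1}.
\]
The functions $F_1(y)-1/y$, $F_{-1}(y)$ and $F_{\pm i}(y)$ are bounded on $(0,\infty)$, and each tends to $-1/2$ as $y\downarrow0$. Dominated convergence gives the result, with $c=\int_{\Pi'\cap\{\kappa=1\}}T^{-1}d\mu$.
\end{proof}

\section{Spheres of revolution}\label{sec:sphere}

\subsection{Prescribing the action}
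Let $S\in C^\infty(\RR)$ be real and supported in $[0,1]$. We associate a metric with $S$ by Abel inversion, as in the classical study of Zoll surfaces of revolution \cite[Chapter 4]{Be}.

Put $\tilde S(v)=S(\sqrt v)$ for $v\geq0$, and $\tilde S(v)=0$ for $v<0$. This function is smooth, because $S$ is flat at $0$. Define
\[
H(w)=\int_w^\infty\frac{\tilde S''(v)}{\sqrt{v-w}}\,dv,\qquad f(r)=2\sin^2r\,|\cos r|\,H(\sin^2r),
\]
and, in polar coordinates $0\leq r\leq\pi$ on $\Sph^d$,
\[
g_S=(1+f(r))^2dr^2+\sin^2r\;g_{\Sph^{d-1}}.
\]
The function $H$ is smooth and vanishes for $w\geq1$. Hence $f/\sin^2r$ is a smooth function of $\cos r$. Since $\sin^2r\,dr^2=(d\cos r)^2$, the tensor $g_S$ is smooth on $\Sph^d$, and it tends to the round metric in $C^\infty$ as $S\to0$ in $C^\infty$. From now on $S$ is so small that
\begin{equation}\label{eq:small}
|f|\leq1/2,\qquad|S|+|S'|\leq1/2.
\end{equation}

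Let $E=|\xi|_{g_S}$, and let $J$ be the length of the angular part of $\xi$ with respect to $g_{\Sph^{d-1}}$. These functions Poisson commute, and $p=J/E$ takes values in $[0,1]$. When $0<p<1$, the coordinate $r$ oscillates between the two solutions of $\sin r=p$. The radial action is
\[
\mathcal A(E,J)=\frac1\pi\int_{\sin r>p}(1+f)\Big(E^2-\frac{J^2}{\sin^2r}\Big)^{1/2}dr=E\,\mathsf a(p).
\]
Differentiating and substituting $w=\sin^2r$, we get
\[
\mathsf a'(p)=-\frac p\pi\int_{p^2}^1\Big(\frac1{w\sqrt{1-w}}+2H(w)\Big)\frac{dw}{\sqrt{w-p^2}}=-1+2p\,\tilde S'(p^2).
\]
Here we used $\int_v^\infty H(w)(w-v)^{-1/2}dw=-\pi\tilde S'(v)$, which follows from Fubini's theorem. As $\mathsf a(1)=0$,
\begin{equation}\label{eq:action}
\mathsf a(p)=1-p+S(p).
\end{equation}

\begin{lemma}\label{lem:classical}
Every geodesic of $g_S$ with $0<p<1$ and $S'(p)=0$ is closed. The Hamilton flow of $q=E(1+\tilde S(p^2))$ at time $2\pi$ is the identity of $T^*\Sph^d\setminus0$.
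\end{lemma}

\begin{proof}
Suppose that $0<p<1$. The radial motion under $\Phi^t$ has period $2\pi\partial_E\mathcal A$. During one period, the angular variables advance along a great circle of $\Sph^{d-1}$ through the angle $-2\pi\partial_J\mathcal A=2\pi(1-S'(p))$. This proves the first claim.

By \eqref{eq:action}, $q=\mathcal A+J$. Its flow at time $2\pi$ is the flow of $E$ for time $2\pi\partial_E\mathcal A$, followed by the flow of $J$ for time $2\pi\partial_J\mathcal A+2\pi$. The total angle is $2\pi$, so this is the identity on the dense set $\{0<p<1\}$, and hence everywhere.
\end{proof}

\subsection{Eigenvalues}
Put $c_0=(d-1)/2$ and $P=(\Delta+c_0^2)^{1/2}$. Let $D_\ell$ be the dimension of the space of spherical harmonics of degree $\ell$ on $\Sph^{d-1}$, and let $L_\ell=\ell+d/2-1$. Separating variables, we label the eigenvalues of $P$ as $\lambda_{n\ell}$, with $n,\ell\geq0$, increasing in $n$ and each counted $D_\ell$ times. For the round metric $\lambda_{n\ell}=n+L_\ell+\frac12$.

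The next lemma is a Bohr--Sommerfeld rule of the kind proved by Colin de Verdi\`ere \cite{CdV2}. We include a proof, following his method, to cover all dimensions.

\begin{lemma}\label{lem:BS}
Uniformly in $n$ and $\ell$,
\[
\lambda_{n\ell}\big(1+S(L_\ell/\lambda_{n\ell})\big)=n+L_\ell+\tfrac12+O(1/\lambda_{n\ell}).
\]
\end{lemma}

\begin{proof}
The angular Laplacian is minus a sum of squares of Killing fields of $g_S$. Thus $\Omega=\Delta_{\Sph^{d-1}}+(d/2-1)^2$ is a differential operator on $\Sph^d$ which commutes with $P$. It has eigenvalues $L_\ell^2$ and principal symbol $J^2$. On half-densities, $\Omega$ and the powers of $P$ have zero subprincipal symbol. Since $\{J^2,E\}=0$, so does the self-adjoint operator $B=\Omega P^{-2}$, which has order zero and principal symbol $p^2$.

By the functional calculus \cite{St,CdV1}, $\tilde S(B)$ is a classical operator of order zero, with principal symbol $\tilde S(p^2)$ and subprincipal symbol $\tilde S'(p^2)\sub B=0$. Therefore
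\[
Q=P\big(1+\tilde S(B)\big)
\]
is a positive elliptic operator of order one, with principal symbol $q$ and zero subprincipal symbol. Its eigenvalues are the left sides in the lemma.

By Lemma \ref{lem:classical}, $W=e^{-2\pi i(Q-c_0)}$ is a classical pseudodifferential operator of order zero. Formula \eqref{eq:maslov} applies to $e^{-itQ}$ as well, so the principal symbol of $W$ is a constant power of $i$.

Now replace $S$ by $\theta S$, with $0\leq\theta\leq1$. All these operators depend smoothly on $\theta$, and $W=\mathrm{Id}$ at $\theta=0$. Hence the principal symbol of $W$ is always $1$, and $(W-\mathrm{Id})P$ is bounded on $L^2$, uniformly in $\theta$. The eigenvalue of $Q$ with label $(n,\ell)$ is therefore within $C/\lambda_{n\ell}$ of $c_0+\ZZ$. By the min-max principle for fixed $\ell$, the number $\lambda_{n\ell}$ is continuous in $\theta$ and uniformly comparable to $n+\ell+1$. For large $n+\ell$ the nearest point of $c_0+\ZZ$ is thus independent of $\theta$, and at $\theta=0$ it is $n+L_\ell+\frac12$.
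\end{proof}

Let $\zeta(y)=y-\lfloor y+\frac12\rfloor$. This function is $1$-periodic, has mean zero, and is bounded by $1/2$. Define
\begin{equation}\label{eq:Y}
Y(\lambda)=\lambda^{1-d}\sum_{L_\ell\leq\lambda}D_\ell\,\zeta(y_\ell),\qquad y_\ell=\lambda\,\mathsf a(L_\ell/\lambda).
\end{equation}

\begin{lemma}\label{lem:count}
There are constants $C,C_S$ and a nondecreasing function $N_S$ such that, for large $\lambda$,
\begin{gather}
N_S(\lambda-C/\lambda)\leq N(\lambda)\leq N_S(\lambda+C/\lambda),\label{eq:sandwich}\\
N_S(\lambda)=C_S\lambda^d-\lambda^{d-1}Y(\lambda)+O(\lambda^{d-2}).\label{eq:NS}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{eq:small}, the function $\lambda\mapsto\lambda(1+S(L_\ell/\lambda))$ has derivative in $[1/2,3/2]$. Let $\lambda'_{n\ell}$ be the point where it equals $n+L_\ell+\frac12$, and let $N_S$ count these points with multiplicities $D_\ell$. By Lemma \ref{lem:BS}, $\lambda'_{n\ell}$ is within $O(1/\lambda_{n\ell})$ of the eigenvalue $(\lambda_{n\ell}^2-c_0^2)^{1/2}$ of $\sqrt\Delta$. This gives \eqref{eq:sandwich}.

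If $L_\ell>\lambda$, no $\lambda'_{n\ell}$ is at most $\lambda$. If $L_\ell\leq\lambda$, then $y_\ell\geq0$, and $\lambda'_{n\ell}\leq\lambda$ means that $n+\frac12\leq y_\ell$. Hence
\[
N_S(\lambda)=\sum_{L_\ell\leq\lambda}D_\ell\,y_\ell-\lambda^{d-1}Y(\lambda).
\]
Let $\Gamma(p)=|p|^{d-2}\mathsf a(|p|)/(d-2)!$ for $|p|\leq1$, extended by zero. For $d=2$ we have $D_0=1$ and $D_\ell=2$ otherwise. For $d=3$ we have $D_\ell=2L_\ell$. For $d\geq4$,
\[
D_\ell=\frac{2L_\ell}{(d-2)!}\prod_{j=1}^{d-3}(\ell+j)=\frac{2L_\ell^{d-2}}{(d-2)!}+O(L_\ell^{d-4}).
\]
In each case
\[
\sum_{L_\ell\leq\lambda}D_\ell\,y_\ell=\lambda^{d-1}\sum_{L\in\ZZ+d/2}\Gamma(L/\lambda)+O(\lambda^{d-2}).
\]
The function $\Gamma$ is Lipschitz and $\Gamma'$ has bounded variation, so $\hat\Gamma(t)=O(|t|^{-2})$. By Poisson summation the last sum is $\lambda\int\Gamma+O(1/\lambda)$, which proves \eqref{eq:NS}.
\end{proof}

\subsection{A random choice of the action}

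\begin{proposition}\label{prop:random}
Let $\omega$ be subpolynomial and $\varepsilon>0$. There are functions $S$ as above, arbitrarily small in $C^\infty$, such that $\{S'\neq0\}$ has Lebesgue measure less than $\varepsilon$ and $g_S$ has Weyl remainder $O(\lambda^{d-1}/\omega(\lambda))$.
\end{proposition}

\begin{proof}
We first choose the scales. Put
\[
\omega_1(\lambda)=\log\lambda+\sup_{1\leq t\leq2\lambda}\omega(t),\qquad n(\lambda)=\lceil4\log_2\omega_1(\lambda)\rceil,
\]
and
\[
\Lambda_n=\inf\{\lambda\geq1:n(\lambda)\geq n\},\qquad h_n=2^n/\Lambda_n.
\]
Since $2^{n(\lambda)}$ is subpolynomial, $h_n=O(2^{-kn})$ for every $k$. Also
\begin{equation}\label{eq:scale}
\lambda h_n\geq2^n\quad\text{when }n=n(\lambda).
\end{equation}

For $n\geq2$ choose $\phi_n\in C_c^\infty((0,1))$, equal to $1$ on $[2^{-n},1-2^{-n}]$, with $|\phi_n^{(k)}|\leq C_k2^{kn}$. Let $X_{nj}$ be independent random variables, uniform on $[0,1]$, and set
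\[
S(p)=\sum_{n\geq n_0}h_n\sum_{j=0}^{2^n-1}X_{nj}\,\phi_n(2^np-j).
\]
The $n$th term has $C^k$ norm at most $C_kh_n4^{kn}$. So the series converges in $C^\infty$, and it is arbitrarily small for large $n_0$, whatever the values of the $X_{nj}$. The derivative of the $n$th term vanishes outside
\[
Z_n=\{p\in[0,1]:\dist(p,2^{-n}\ZZ)\leq4^{-n}\},
\]
a set of measure $2^{1-n}$. Thus $\{S'\neq0\}$ has measure at most $2^{2-n_0}$. Fix a large $n_0$.

Next we estimate the sum \eqref{eq:Y}, each term of which is $O(1/\lambda)$. Let $\lambda$ be so large that $n=n(\lambda)$ satisfies $n\geq n_0$ and $4^n\leq\lambda$. Condition on all $X_{n'j}$ with $n'\neq n$. There are $O(2^{-n}\lambda)$ indices $\ell$ with $L_\ell/\lambda\in Z_n$, and they contribute $O(2^{-n})$ to $Y(\lambda)$. For each of the other indices,
\[
y_\ell=y_\ell^0+\lambda h_nX_{nj},\qquad j=\lfloor2^nL_\ell/\lambda\rfloor,
\]
where $y_\ell^0$ is fixed by the conditioning. Since $\zeta$ has mean zero, \eqref{eq:scale} shows that the conditional expectation of $\zeta(y_\ell)$ is at most $2^{-n}$ in absolute value.

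Group these terms according to $j$. We obtain $2^n$ conditionally independent random variables, each bounded by $C2^{-n}$, whose sum has conditional expectation $O(2^{-n})$. Hoeffding's inequality \cite{Hoe} says that a sum of $K$ independent variables bounded by $b$ deviates from its mean by more than $t$ with probability at most $2\exp(-t^2/(2Kb^2))$. Taking $t=2^{-n/4}$ gives
\[
\mathbb P\big(|Y(\lambda)|>C2^{-n/4}\big)\leq2\exp(-c\,2^{n/2})\leq2\exp(-c\log^2\lambda).
\]
These probabilities are summable over $\lambda=\sqrt k$, $k\in\mathbb N$. By the Borel--Cantelli lemma and \eqref{eq:NS}, almost surely
\[
N_S(\lambda)=C_S\lambda^d+O\big(\lambda^{d-1}/\omega_1(\lambda)\big)\quad\text{for }\lambda^2\in\mathbb N.
\]
Fix such an $S$.

Finally, let $\lambda$ be any large number. By \eqref{eq:sandwich} and monotonicity there are $\lambda_\pm=\lambda+O(1/\lambda)$ with $\lambda_\pm^2\in\mathbb N$ and $N_S(\lambda_-)\leq N(\lambda)\leq N_S(\lambda_+)$. We have $\lambda_\pm^d=\lambda^d+O(\lambda^{d-2})$ and $\omega_1(\lambda_\pm)\geq\omega(\lambda)$. Hence $N(\lambda)=C_S\lambda^d+O(\lambda^{d-1}/\omega(\lambda))$, and $C_S$ is necessarily the Weyl constant.
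\end{proof}

\section{Spectral asymptotics}

\subsection{Proof of Proposition \ref{prop:criterion}}
Let $\nu=T_*(\mu|_\Pi)$. We must show that $R(\lambda)=o(\lambda^{d-1})$ if and only if $\nu\in\Raj$. Throughout, $\chi$ ranges over $C_c^\infty((0,\infty))$.

Suppose that $R(\lambda)=o(\lambda^{d-1})$. By \eqref{eq:IR} and \eqref{eq:trace}, $\chi m\in\Raj$ for every $\chi$. By Lemma \ref{lem:rajchman}, the restriction of $|m^{\mathrm s}|$ to each interval $[1/n,n]$ lies in $\Raj$. Take all dilates of these restrictions by positive rational factors, and add them with positive weights to get a finite measure $\sigma\in\Raj$.

Decompose $\nu=\nu_1+\nu_2$, where $\nu_1\ll\sigma$ and $\nu_2$ is carried by a Borel set $E_0\subset(0,\infty)$ with $\sigma(E_0)=0$. Let $E$ be the union of the positive rational dilates of $E_0$. Then $|m^{\mathrm s}|(E)=0$. Since $kT\in E$ if and only if $T\in E$, the restriction of $m^{\mathrm s}$ to $E$ is the measure $m'$ of Lemma \ref{lem:mass} for $\Pi'=T^{-1}(E)$. That lemma gives $\nu(E)=0$. Thus $\nu=\nu_1\ll\sigma$, and $\nu\in\Raj$.

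Conversely, suppose that $\nu\in\Raj$. By \eqref{eq:singular}, $\chi m^{\mathrm s}$ is absolutely continuous with respect to a finite sum of dilates of $\nu$. Hence $\chi m\in\Raj$, and \eqref{eq:trace} gives $I_\chi(\lambda)=o(\lambda^{d-1})$ for every $\chi$.

Let $\rho$ be a positive even Schwartz function with integral $1$, such that $\hat\rho$ is supported near $0$. By \cite[Proposition 2.1]{DG},
\[
(\rho*N')(\lambda)=O(\lambda^{d-1}),\qquad(\rho*N)(\lambda)=\frac{\mu(S^*M)}{d\,(2\pi)^d}\,\lambda^d+o(\lambda^{d-1}).
\]
The Tauberian theorem \cite[Theorem B.5.1]{SV} states that the first of these bounds, together with $\check\chi*N'=o(\lambda^{d-1})$ for all $\chi$, implies $N=\rho*N+o(\lambda^{d-1})$. Therefore $R(\lambda)=o(\lambda^{d-1})$. \qed

\subsection{Proof of Theorem \ref{thm:example}}
We begin with (b). Rescaling the radial component of a covector by $1+f$ identifies the cosphere bundle of $g_S$ with that of the round metric. This identification preserves $p$, and the two Liouville measures differ by the factor $1+f\in[1/2,3/2]$. For the round metric, $p^2$ is a nonconstant real analytic function, so the distribution of $p$ is absolutely continuous. If $\{S'\neq0\}$ has small enough Lebesgue measure, Lemma \ref{lem:classical} therefore gives \eqref{eq:most}. Part (b) now follows from Proposition \ref{prop:random}.

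For (a) we need a weak relative form of the bumpy metric theorem \cite{An}.

\begin{lemma}\label{lem:bumpy}
Let $O$ be an open subset of $(M,g)$. There are arbitrarily small $u\in C^\infty(M)$, vanishing outside $O$, such that the closed geodesics of $e^{2u}g$ which meet $O$ have Liouville measure zero.
\end{lemma}

\begin{proof}
Choose $u_j\in C_c^\infty(O)$ whose span is $C^1$-dense in $C_c^\infty(O)$, with $\|u_j\|_{C^j}\leq2^{-j}\varepsilon_0$ for a small $\varepsilon_0$. For $\theta\in[0,1]^{\mathbb N}$, equipped with the product measure, let $u=\sum\theta_ju_j$. Let $\Phi_\theta^t$ be the flow of $E_\theta=e^{-u}|\xi|_g$ on $T^*M\setminus0$.

Let $\mathcal P_j$ be the set of $(\theta,z)$ such that, for some $t>0$, we have $\Phi_\theta^tz=z$ and the vectors $\partial_t\Phi^t_\theta z$ and $\partial_{\theta_j}\Phi^t_\theta z$ are linearly independent. This set is $\sigma$-compact. If we fix $z$ and all coordinates of $\theta$ other than $\theta_j$, then such pairs $(t,\theta_j)$ are isolated solutions of $\Phi_\theta^tz=z$, so there are only countably many. By Fubini's theorem $\mathcal P_j$ is a null set.

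It remains to show that if $z$ is periodic for $\Phi^t_\theta$ and its geodesic $\gamma$ meets $O$, then $(\theta,z)$ lies in some $\mathcal P_j$. Indeed, almost every $\theta$ then has the required property.

Let $T$ be the least period of $z$. A prime closed geodesic has finitely many self-intersections, so there is $t_1\in(0,T)$ such that $\gamma(t_1)$ lies in $O$ and is visited only once. Choose a normal Jacobi field $V$ with $V(t_1)\neq0$. It is the projection of a solution $\widetilde V$ of the linearized flow which is tangent to the level set of $E_\theta$. The symplectic pairing of $\widetilde V(T)$ with $\partial_t\Phi^t_\theta z|_{t=T}$ is then zero. By variation of constants, its pairing with $\partial_{\theta_j}\Phi^T_\theta z$ is, up to sign,
\[
E_\theta(z)\int_0^Tdu_j(V(t))\,dt.
\]
The functional $v\mapsto\int_0^Tdv(V(t))\,dt$ is $C^1$-continuous. It is nonzero on $C_c^\infty(O)$: take for $v$ a bump function at $\gamma(t_1)$, multiplied by a function that vanishes on $\gamma$ near that point and increases in the direction $V(t_1)$. So it is nonzero on some $u_j$, and $(\theta,z)\in\mathcal P_j$.
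\end{proof}

Take a metric $g_S$ from (b), with $\omega\to\infty$. Denote its periodic set and Liouville measure by $\Pi_S$ and $\mu_S$. By Proposition \ref{prop:criterion}, $\nu_S=T_*(\mu_S|_{\Pi_S})$ lies in $\Raj$. Choose $r_0>0$ so small that
\begin{equation}\label{eq:band}
\mu_S\big(\Pi_S\cap\{p\geq\sin r_0\}\big)>(1-\varepsilon)\,\mu_S(S^*\Sph^d).
\end{equation}
Identify $\{r\geq r_0\}\subset\Sph^d$ with a smooth closed ball in $M$, and let $O\subset M$ be its complement. Extend $g_S$ smoothly from the ball to $M$. After shrinking the extension outside a thin collar, we may assume that $M$ has smaller volume than $(\Sph^d,g_S)$. Then perturb the metric by Lemma \ref{lem:bumpy}, keeping this inequality.

The geodesics of $M$ that never meet $O$ are exactly the geodesics of $g_S$ with $p\geq\sin r_0$. Up to a null set, the periodic set of $M$ is therefore $\Pi_S\cap\{p\geq\sin r_0\}$, with the same periods and the same measure. Now \eqref{eq:band} gives \eqref{eq:most}. Moreover $T_*(\mu|_\Pi)\leq\nu_S$, so $T_*(\mu|_\Pi)\in\Raj$ by Lemma \ref{lem:rajchman}. By Proposition \ref{prop:criterion}, $R(\lambda)=o(\lambda^{d-1})$. \qed

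\subsection{Proof of Theorem \ref{thm:converse}}
We may assume that $\delta<1$. Consider (b) first, and let $m_1,m_2$ be the measures given by Proposition \ref{prop:trace} for the two manifolds. Fix $\chi\in C_c^\infty((0,\infty))$ and put $\sigma=\chi(m_1-m_2)$. Since $\check\chi$ is a Schwartz function, the hypothesis gives
\[
\int_\Lambda^{2\Lambda}\big|\check\chi'*(N_1-N_2)\big|\,d\lambda=O(\Lambda^{d-\delta}).
\]
By \eqref{eq:I} and \eqref{eq:trace}, it follows that $\int_\Lambda^{2\Lambda}|\check\sigma|\,d\lambda=O(\Lambda^{1-\delta})$. As $\check\sigma$ is bounded, the same estimate holds for $|\check\sigma|^2$. Summing over dyadic $\Lambda$ verifies the hypothesis of Lemma \ref{lem:riesz} for $(1-\delta)/2<s<1/2$.

The set $\Lsp_1\cup\Lsp_2$ has Hausdorff dimension zero, so $\sigma$ vanishes on it. This set has Lebesgue measure zero and carries both singular parts. Since $\chi$ was arbitrary, $m_1^{\mathrm s}=m_2^{\mathrm s}$. Lemma \ref{lem:mass} now gives $\mu_1(\Pi_1)=\mu_2(\Pi_2)$.

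For (a), apply the same argument to $\sigma=\chi m$, using \eqref{eq:IR} in place of \eqref{eq:I}. It gives $m^{\mathrm s}=0$, and hence $\mu(\Pi)=0$. The last assertion of the theorem follows from (b), because isospectral manifolds have the same dimension. \qed

\end{document}
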